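# Dissipative solutions of the variational wave equation: non-uniqueness, existence, and generic well-posedness

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that dissipative solutions of $u_{tt}-c(u)(c(u)u_x)_x=0$ are not unique. For every nonconstant wave speed, including those with $c'>0$, a dense set of Lipschitz data admits a continuum of dissipative solutions, and no continuous selection exists. We also prove that, without any monotonicity of $c$, dissipative solutions exist for all finite-energy data, and are unique and stable for a residual set of data.

## 1. Introduction

We study
$$u_{tt}-c(u)\big(c(u)u_x\big)_x=0,\qquad (u,u_t)|_{t=0}=f=(u_0,u_1).\tag{1.1}$$
Throughout, $c\in C^2$, $\kappa^{-1}\le c\le\kappa$, and $c',c''$ are bounded. This includes the liquid crystal speed $c^2=c_1^2\cos^2u+c_2^2\sin^2u$. Put
$$R=u_t+cu_x,\qquad S=u_t-cu_x,\qquad a=\frac{c'}{4c},\qquad E(t)=\frac14\int(R^2+S^2)\,dx .$$
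Smooth solutions satisfy $R_t-cR_x=a(R^2-S^2)$ and $S_t+cS_x=a(S^2-R^2)$.

Let $\mathcal H$ be the Banach space of data with norm $|u_0(0)|+\|u_0'\|_{L^2}+\|u_1\|_{L^2}$. A *weak solution* is a continuous function on $[0,\infty)\times\mathbb R$, with $u_t,u_x\in L^\infty_tL^2_x$, that satisfies (1.1) in distributions. Then $R,S$ are weakly continuous in $t$ with values in $L^2$. Solutions carry the topology of locally uniform convergence.

### Known results

Gradients can blow up in finite time [9]. The concentrated energy may then be returned to the solution (conservative solutions) or discarded (dissipative solutions).

The conservative problem is well posed. Bressan and Zheng proved existence [6], Holden and Raynaud constructed a semigroup [11], Bressan, Chen and Zhang proved uniqueness [2], and Bressan and Chen proved Lipschitz dependence in a suitable metric [1].

Dissipative solutions were constructed by Zhang and Zheng when $c'\ge0$ and $c'(u_0)>0$ [15], and by Bressan and Huang when $c'>0$ [4]. These hypotheses exclude general data for the liquid crystal speed. Bressan and Huang ask for a semigroup of dissipative solutions and leave uniqueness open. To my knowledge, these are the best previous results.

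For the related one-directional equations, dissipative solutions are unique. This holds for Hunter–Saxton [3, 7, 14], its generalization with convex flux [5], and Camassa–Holm [10, 12]. For nonconvex flux, continuous dependence can fail [5].

### New results

Dissipative solutions are defined in Section 2 for every $c$, by extending the rule of [4]. Let $\operatorname{Sol}(f)$ be the set of those with data $f$.

**Theorem 1 (non-uniqueness).** *Let $c$ be nonconstant. There is a dense set of $f\in\mathcal H$, with $u_0',u_1$ bounded and compactly supported, such that:*

*(a) $\operatorname{Sol}(f)$ contains a continuum of distinct solutions;*

*(b) every map assigning to each datum in $\mathcal H$ one of its dissipative solutions is discontinuous at $f$.*

The construction is local and takes place where $c'(u)\ne0$. One can also take $u_0$ compactly supported.

**Theorem 2 (existence and generic well-posedness).** *For every $c$ and $f\in\mathcal H$, the set $\operatorname{Sol}(f)$ is nonempty. If $f_j\to f$ and $u_j\in\operatorname{Sol}(f_j)$, a subsequence of $u_j$ converges to an element of $\operatorname{Sol}(f)$. For $f$ in a dense $G_\delta$ subset of $\mathcal H$, $\operatorname{Sol}(f)$ is a single point, and so the whole sequence converges.*

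For $c'>0$, the class has an intrinsic description.

**Theorem 3.** *Let $c'>0$. A weak solution is dissipative if and only if $R,S$ are locally bounded below in $\{t>0\}$ and $\limsup_{t\downarrow0}E(t)\le E(0)$.*

Thus the one-sided condition that gives uniqueness for the Hunter–Saxton equation fails to do so for (1.1). No additional admissibility criterion can select a dissipative solution for every datum continuously.

The data in Theorem 1 have $u_0$ Lipschitz and $u_1$ bounded. I do not know whether $C^\infty$ data can lose uniqueness.

### The mechanism

The following heuristic is not used in the proofs. Take $a=1$. A backward packet of large amplitude $R$ collapses after time $1/R$, and its energy $e=\int R^2dt$ is discarded. Let it collapse while crossing a thin forward packet with $S=1/T$.

If the collapse is delayed by $\tau$, then $S$ is lowered by $e$ on an extra slice of duration $\tau$. Hence $\int S^2dt$ drops by $2e\tau/T$. The forward packet next crosses a second backward packet, of amplitude $\tilde R$, duration $w<T$ and energy $\tilde e=\tilde R^2w$. The perturbation raises $\tilde R$ by $2e\tau/T$, and shifts the second collapse by $\tilde\tau$, where
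$$\tilde e\tilde\tau=-\frac{2w}{T}\,e\tau .$$
For $w/T=3/4$, the error grows by the factor $3/2$. Infinitely many such steps, accumulating backward in time, produce a nonzero difference from a zero one.

## 2. Dissipative solutions

We use the characteristic coordinates of [6], with square roots of the length and energy densities as unknowns. Put $v=V(u)=\int_0^u\sqrt c$. Regard $c$ and $k=a/\sqrt c$ as functions of $v$. Then $k$ is bounded and Lipschitz, and $d\sqrt c/dv=2k\sqrt c$.

On $\Omega=\{X+Y\ge0\}$ consider
$$\begin{aligned}
A_Y&=-k\psi C^2B,& B_Y&=-k\psi D^2A,& v_Y&=\psi CD,\\
C_X&=-k\varphi A^2D,& D_X&=-k\varphi B^2C,& v_X&=\varphi AB .
\end{aligned}\tag{2.1}$$
At $(X,Y)=(x,-x)$ prescribe
$$v=V(u_0),\qquad A=C=(4c(u_0))^{-1/4},\qquad B=R_0A,\qquad D=S_0C.\tag{2.2}$$
The equations hold in integrated form on almost every line. We require $v$ to be continuous. On each triangle $\Delta_r=\Omega\cap\{X,Y\le r\}$ we require $|A|+|B|\le g(X)$ and $|C|+|D|\le g(Y)$ for some $g\in L^2$. The weights obey the following rule.

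> **(D)** For a.e. $X$, the function $Y\mapsto\varphi(X,Y)\in[0,1]$ starts at $1$, is nonincreasing, is locally constant where $A\neq0$, and satisfies $\varphi A\ge0$. The same holds for $X\mapsto\psi(X,Y)$, with $C$ in place of $A$.

Thus energy is removed only where it has concentrated, and all of it is removed before $A$ or $C$ becomes negative. A label *dies* when its weight becomes zero. If $c'>0$, then $A$ never becomes positive after its first zero, and (D) is the rule of [4], whose angle variable is $2\arctan(B/A)$.

By (D), $\varphi$ may be treated as a constant when a multiple of $\varphi A$ is differentiated in $Y$. The same holds for $\psi C$ and $X$.

**Lemma 2.1.** *There is a continuous map $\Phi=(t,x)$, equal to $(0,X)$ on $\partial\Omega$, with*
$$t_X=\frac{\varphi A^2}{\sqrt c},\qquad t_Y=\frac{\psi C^2}{\sqrt c},\qquad x_X=ct_X,\qquad x_Y=-ct_Y,\tag{2.3}$$
$$t/\kappa\le X-x\le\kappa t,\qquad t/\kappa\le x+Y\le\kappa t.\tag{2.4}$$
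*Moreover $(A,B)^T=M(A_0,B_0)^T$ and $(C,D)^T=M^*(C_0,D_0)^T$, where the subscript $0$ denotes the initial value on the same line. The matrices $M,M^*$ have determinant $1$ and are bounded on $\Delta_r$ by a constant $\Lambda(r,E(0))$.*

*Proof.* Both mixed derivatives of $t$ equal $-2kc^{-1/2}\varphi\psi(ABC^2+A^2CD)$. Both mixed derivatives of $x$ equal $2a\varphi\psi(A^2CD-ABC^2)$. So $\Phi$ exists, and (2.4) follows by integration. Next,
$$(\sqrt c\,\varphi B^2)_Y\le2a\varphi\psi(B^2CD-ABD^2)\le-(\sqrt c\,\psi D^2)_X .$$
Combine this with $x_{XY}=x_{YX}$ and integrate over the triangle with vertex $(X,Y)$:
$$\int_{-Y}^X\sqrt c\,\varphi(A^2+B^2)\,dX'+\int_{-X}^Y\sqrt c\,\psi(C^2+D^2)\,dY'\le X+Y+2E(0).\tag{2.5}$$
Let $M$ be the fundamental matrix of
$$M_Y=-GM,\qquad G=k\begin{pmatrix}0&\psi C^2\\ \psi D^2&0\end{pmatrix}.$$
Since $G$ is traceless, $\det M=1$. Gronwall's inequality and (2.5) bound $M$. The case of $M^*$ is symmetric. ∎

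**Proposition 2.2.** *The relation $V(u\circ\Phi)=v$ defines a weak solution $u$ of (1.1), with the following properties and their analogues for $S$.*

*(a) $RS\in L^2_{\rm loc}$. There are measures $\nu_\pm\ge0$, concentrated on $\{c'(u)=0\}$, such that*
$$(R_\pm^2+\nu_\pm)_t-\big(c(R_\pm^2+\nu_\pm)\big)_x\le2a(R^2S-RS^2)\mathbf 1_{\pm R>0},$$
*with initial value $(R_0)_\pm^2$. Here $R_\pm=\max(\pm R,0)$.*

*(b) $E(t)\le E(0)$ and $[u]_{C^{1/2}}\lesssim E(0)^{1/2}$.*

*(c) At almost every point $\Phi(X,Y)$, $(X,Y)\in\Delta_r$, for which $a\ge a_0>0$ on the vertical segment below $(X,Y)$,*
$$R\ge-\Lambda'(r,E(0))-\min\{(R_0(X))_-,\ 1/(a_0t)\}.$$

**Definition.** The functions $u$ obtained in this way are the *dissipative solutions*.

*Proof.* By (2.4), $\Phi$ is proper. It is a homeomorphism between the boundaries, so by degree it maps onto $\{t\ge0\}$. Along horizontal and vertical segments, $|\Delta x|\asymp|\Delta t|$ and, locally, $|\Delta v|^2\lesssim|\Delta t|$.

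Suppose $\Phi(P)=\Phi(P')$. The rectangle with corners $P,P'$ lies in $\Omega$, by (2.4). By monotonicity, either $t$ or $x$ is constant on it. Hence $t,x,v$ are all constant on it. Thus $u$ is well defined and continuous, and the fibres of $\Phi$ are connected.

After the relabelling $X\mapsto\int^X(1+g^2)$, and likewise for $Y$, the map $\Phi$ is Lipschitz. By the area formula, almost every fibre is a single point and
$$dx\,dt=2\varphi\psi A^2C^2\,dX\,dY.$$
Define for now $R=B/A$ and $S=D/C$, as functions of a.e. $(t,x)$. For a test function $\chi$ and a density $\rho$,
$$\iint\rho(\chi_t-c\chi_x)\,dx\,dt=\iint2\sqrt c\,\varphi A^2\rho\,(\chi\circ\Phi)_Y\,dX\,dY.\tag{2.6}$$
On $\{A=0\}$ we have $B\ne0$, and $A_Y=0$ almost everywhere. With the symmetric statement, this gives
$$k\psi C^2=0\ \text{ a.e. on }\{A=0\},\qquad k\varphi A^2=0\ \text{ a.e. on }\{C=0\}.\tag{2.7}$$
Integrate by parts in (2.6), with $\rho=\theta(u)$, $\theta\in C^1$, and with $\rho=R$. Using (2.1) and (2.7), we obtain
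$$\theta(u)_t-(c\theta(u))_x=2a(S-R)\theta+\theta'S,\qquad R_t-(cR)_x=-a(R-S)^2,\tag{2.8}$$
with the correct initial values. Symmetrically, $\theta(u)_t+(c\theta(u))_x=2a(R-S)\theta+\theta'R$. Adding the two identities for $\theta=u$ gives $2u_t=R+S$. Subtracting them for $\theta=u/c$ gives $2cu_x=R-S$. The second equation of (2.8) is then (1.1).

For (a), note that $\iint R^2S^2\,dx\,dt\le2\iint B^2D^2\,dX\,dY$. Repeat the integration by parts with $2\sqrt c\,\varphi B_\pm^2$, using $\varphi_Y\le0$. This gives (a), where $\nu_\pm$ is the image under $\Phi$ of $2\varphi\psi B_\pm^2C^2\mathbf 1_{A=0}\,dX\,dY$. By (2.7), it is concentrated where $k=0$.

The sources of the four inequalities in (a) sum to zero. Testing their sum on cones gives $E(t)\le E(0)$. The Hölder bound follows from $u_t,u_x\in L^\infty_tL_x^2$.

For (c), at a first zero of $A$ we must have $B>0$. The region $\{A\le0,\ B>0\}$ is invariant while $k>0$. So $A>0$ at $(X,Y)$ implies $A>0$ on the segment below. There the function $\tilde R=R+\int_{-X}^Yk\psi D^2\,dY'$ satisfies $\tilde R_Y=aR^2t_Y$. It is nondecreasing, and $\tilde R_Y\ge a_0\tilde R^2t_Y$ while $\tilde R<0$. Hence $\tilde R\ge\max\{R_0,-1/(a_0t)\}$, and (2.5) gives (c). ∎

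We record one consequence of (2.4) and (b). For two sequences of dissipative solutions with bounded energies,
$$(\Phi_j,v_j)-(\tilde\Phi_j,\tilde v_j)\to0\quad\Longrightarrow\quad u_j-\tilde u_j\to0,\tag{2.9}$$
where both limits are locally uniform.

## 3. Proof of Theorem 2

Rule (D) is discontinuous. It becomes Lipschitz when each label carries a continuous distribution of slopes.

Let $u_1$ depend on a parameter $\zeta\in[0,1]$, and write $\langle\cdot\rangle$ for the average in $\zeta$. Let $A,B,C,D,\varphi,\psi$ depend on $\zeta$, while $v,t,x$ do not. In (2.1) and (2.3), replace each of
$$\varphi A^2,\quad \varphi AB,\quad \varphi B^2,\quad \psi C^2,\quad \psi CD,\quad \psi D^2\tag{3.1}$$
by its average, and impose (2.2) and (D) for a.e. $\zeta$. Call such a solution a *mixture*. Lemma 2.1 holds for mixtures with the same proof, and $M,M^*$ do not depend on $\zeta$. If the data do not depend on $\zeta$, then replacing $\varphi,\psi$ by their averages gives an ordinary solution.

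**Lemma 3.1.** *Consider a sequence of mixtures with $u_0^j(0)$ and the energies bounded, and with $\langle(R_0^j)^2+(S_0^j)^2\rangle$ locally uniformly integrable. Along a subsequence, $(\Phi_j,v_j)$ converges locally uniformly, and $M_j$ and $M_j^*$ converge locally uniformly on a.e. vertical and horizontal line, respectively. If the data converge in norm, with $u_1^j$ converging in $L^2(dx\,d\zeta)$, the limit is a mixture with the limit data.*

*Proof.* By Lemma 2.1, $(\Phi_j,v_j)$ is equicontinuous and $M_j$ is equicontinuous in $Y$. Extend $G_j$ by zero outside $\Omega$. For fixed $Y$, the function $\psi_j$ is monotone in $X$, and (2.1) bounds the variations of $v_j,C_j,D_j$. Hence the variation of $G_j(\cdot,Y)$ on $\Delta_r$ is $\lesssim1+\langle S_0^j(-Y)^2\rangle$. Since
$$|M_j(X,Y)-M_j(X',Y)|\lesssim\int|G_j(X,Y')-G_j(X',Y')|\,dY',$$
the functions $M_j(\cdot,Y)$ have uniformly bounded variation. Helly's theorem for rational $Y$, with equicontinuity in $Y$, gives the convergence of $M_j$. The same applies to $M_j^*$.

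If the data converge, then $A_j,B_j,C_j,D_j$ converge in $L^2_{\rm loc}$ and, along a subsequence, locally uniformly on almost every corresponding line. Take weak-$*$ limits of $\varphi_j,\psi_j$. The averages of (3.1) converge weakly in $L^1_{\rm loc}$, so the equations for $M,M^*,v,\Phi$ pass to the limit. So do monotonicity of $\varphi$ and the inequality $\varphi A\ge0$.

Extend $\varphi=1$ and $A=A_0$ below $\partial\Omega$. Fix a compact $Y$-interval with rational endpoints. For a.e. $(X,\zeta)$ such that $A\ne0$ on this interval, $\varphi_j$ is constant on it for large $j$. Hence so is the weak limit. This proves (D). ∎

**Lemma 3.2.** *Let $f\in\mathcal H$ have $u_0',u_1$ bounded, and let $\varepsilon>0$. There is exactly one mixture with data $(u_0,\ u_1+\varepsilon\zeta e^{-|x|})$.*

*Proof.* Work on $\Delta_r$. Let $M$ be any bounded matrix function with determinant $1$, continuous in $Y$. Its first row is bounded away from zero. So the affine function
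$$A=A_0\big[M_{11}+M_{12}(R_0+\varepsilon\zeta e^{-|X|})\big]$$
satisfies $|A|+|A_\zeta|\ge2\eta$ for some $\eta>0$. The function $\mu(X,Y,\zeta)=\min_{Y'\le Y}A(X,Y',\zeta)$ is concave in $\zeta$, with $|\mu_\zeta|\ge\eta$ a.e. on $\{|\mu|\le\eta\}$. Therefore
$$|\{\zeta:|\mu|\le d\}|\le4d/\eta\qquad(0\le d\le\eta).\tag{3.2}$$
Rule (D) thus forces $\varphi=\mathbf 1_{\mu>0}$ a.e., and this choice satisfies (D). By (3.2), the first three averages in (3.1) are Lipschitz functions of the path $M(X,\cdot)|_{[-X,Y]}$ in the supremum norm. The other three are Lipschitz in $M^*$. So $(M,M^*,v)$ solves a locally Lipschitz Volterra system, and Gronwall's inequality in $X+Y$ gives uniqueness.

For existence, truncate the averages in $G$ and its counterpart at a level that is not reached when $|M|,|M^*|\le2\Lambda$. Iterate by solving the linear equations for $M,M^*$ and integrating the equation for $v_Y$, with coefficients from the previous iterate. The iterates are uniformly bounded and the matrices have determinant $1$. The usual Picard estimate gives uniform convergence.

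On any set $\Delta_r\cap\{X+Y\le\tau\}$ where the truncation is inactive,
$$\langle\varphi AB\rangle_Y=-k\big(\langle\varphi B^2\rangle\langle\psi C^2\rangle+\langle\varphi A^2\rangle\langle\psi D^2\rangle\big)=\langle\psi CD\rangle_X .$$
With (2.2), this gives the equation for $v_X$. Lemma 2.1 then gives $|M|,|M^*|\le\Lambda$ there. Since the matrices are Lipschitz along their lines, the truncation never becomes active. ∎

*Proof of Theorem 2.* Approximate $f$ by data with bounded $u_0',u_1$, and apply Lemma 3.2 with $\varepsilon\to0$. Lemma 3.1 gives existence. Together with (2.9), it also gives the assertion about $f_j\to f$.

Fix a metric for locally uniform convergence. By that assertion, the sets
$$\mathcal U_n=\{f:\operatorname{diam}\operatorname{Sol}(f)<1/n\}$$
are open. By Baire's theorem it suffices to prove that they are dense. This route to generic uniqueness goes back to Orlicz [13]; see [8] for a recent use.

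Take $f,\varepsilon$ as in Lemma 3.2, and put
$$f_j=(u_0,\ u_1+\varepsilon\{jx\}e^{-|x|}),$$
where $\{\cdot\}$ is the fractional part. Then $\|f_j-f\|\le\varepsilon$. Choose any dissipative solutions with data $f_j$, and pass to a subsequence as in Lemma 3.1. Let $A,B,\mu$ be obtained from the limit matrix $M$ and the data of Lemma 3.2. For a.e. $X$,
$$(A_j,B_j)(X,Y)-(A,B)(X,Y,\{jX\})\to0$$
locally uniformly in $Y$. So for each $d>0$ and large $j$, depending on $X$,
$$\mathbf 1_{\mu(X,Y,\{jX\})>d}\le\varphi_j(X,Y)\le\mathbf 1_{\mu(X,Y,\{jX\})>-d}.$$
For bounded $h$, measurable in $(X,Y)$ and continuous in $\zeta$, we have $h(X,Y,\{jX\})\rightharpoonup\langle h\rangle$. Apply this with continuous cutoffs of $\mu$, and let $d\to0$ using (3.2). With the symmetric argument, all the products (3.1) converge weakly to the averages of a mixture.

The limit is therefore the unique mixture of Lemma 3.2, whichever solutions were chosen. By (2.9), $\operatorname{diam}\operatorname{Sol}(f_j)\to0$. Hence $\mathcal U_n$ is dense. ∎

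## 4. Proof of Theorem 3

Necessity is Proposition 2.2(b),(c). For sufficiency we integrate between characteristics, as Dafermos does in [7].

Every weak solution satisfies (2.8). Thus each of $\rho=1,\ c^{-1/2},\ R$ satisfies $\rho_t-(c\rho)_x=h$ with $h\in L^1_{\rm loc}$. For $\rho=c^{-1/2}$ we have $h=-2aR\rho$. Backward and forward characteristics are solutions of $\dot y=-c(u)$ and $\dot z=c(u)$. Put $F(u)=\int_0^uc$.

**Lemma 4.1.** *For backward characteristics $y,y_1,y_2$ and a forward characteristic $z$,*
$$\frac d{dt}\int_{y_1}^{y_2}\rho\,dx=\int_{y_1}^{y_2}h\,dx,\qquad
\frac d{dt}\Big[w(t,z)+\int_z^y\rho\,dx\Big]=\int_z^yh\,dx .$$
*In the second identity, $(w,\rho)$ is $(2x,1)$ or $(2F(u),R)$. In a region where $aR$ is bounded below, backward characteristics are unique forward in time and Lipschitz in their starting point.*

*Proof.* Let $\vartheta$ be the Heaviside function smoothed at scale $\varepsilon$. Differentiate
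$$\int\rho\,[\vartheta(x-y_1)-\vartheta(x-y_2)]\,dx\quad\text{and}\quad
\int\Big(w\,\vartheta'(x-z)+\rho\,[\vartheta(x-z)-\vartheta(x-y)]\Big)dx,$$
using $w_t+cw_x=2c\rho$ in the second case. Apart from the integral of $h$, each curve $\ell(t)$ contributes at most a constant times
$$\frac1\varepsilon\int_{|x-\ell|<\varepsilon}|c(u(t,x))-c(u(t,\ell))|\,(1+|R|+|S|)\,dx\lesssim\int_{|x-\ell|<\varepsilon}(1+R^2+S^2)\,dx .$$
This tends to zero boundedly in $t$. The last assertion follows from the case $\rho=c^{-1/2}$ and Gronwall's inequality. ∎

Now let $u$ satisfy the conditions of Theorem 3.

**Step 1.** Assume first that, locally uniformly,
$$\int_{y_1(t)}^{y_2(t)}(1+R_-^2)\,dx\lesssim\int_{y_1(0)}^{y_2(0)}(1+R_0^2)\,dx\tag{4.1}$$
for all backward characteristics $y_1\le y_2$, and likewise for forward ones. Then the characteristics $y(t,X)$ and $z(t,Y)$ starting at $X$ and $-Y$ are unique, and absolutely continuous in their labels.

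Change variables in the first identity of Lemma 4.1. For a.e. $X$, the functions $y_X$, $P=y_X/(2\sqrt c)$ and $Ry_X$ have absolutely continuous representatives in $t$, with
$$(y_X)_t=2a(S-R)y_X,\qquad P_t=-2aRP,\qquad (Ry_X)_t=-a(R-S)^2y_X .$$
By the lower bound on $R$, $P$ stays zero after its first zero $\tau(X)\in(0,\infty]$. For $t<\tau(X)$, put $A=\sqrt P$ and $B=RA$. Then
$$A_t=-aB,\qquad B_t=-aS^2A.\tag{4.2}$$
Thus $B\le B_0$, while (4.1) gives $A^2+B_-^2\lesssim1+R_0^2$. So $|A|+|B|\lesssim1+|R_0(X)|$. Define $C,D,\tau^*(Y)$ symmetrically.

Let $(t,x)(X,Y)$ be the intersection of the two characteristics. Put $v=V(u(t,x))$, $\varphi=\mathbf 1_{t<\tau(X)}$ and $\psi=\mathbf 1_{t<\tau^*(Y)}$. Integrate the second identity of Lemma 4.1 up to the intersection time, and parametrize the enclosed triangle by backward characteristics. Since $(\rho y_X)_t=hy_X$, we get
$$w\big((t,x)(X,Y)\big)=w(0,-Y)+\int_{-Y}^X(\rho y_X)\big(t(X',Y),X'\big)\,dX' .$$
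Hence $x_X=\sqrt c\,\varphi A^2$, $v_X=\varphi AB$ and $t_X=x_X/c$. The $Y$-derivatives follow by symmetry.

Where $\varphi\psi=1$, both $t_X$ and $t_Y$ are positive. So the identities $R=B/A$ and $S=D/C$ remain valid for a.e. such $(X,Y)$. The chain rule turns (4.2) into (2.1) up to the death of each label. Continue $A,B,C,D$ beyond death by their linear equations. Then (D) holds, and $u$ is dissipative.

**Step 2.** We prove (4.1). For the solution restarted at any $t_0>0$, it follows from the lower bounds and Lemma 4.1. Step 1 and Lemma 2.1 then give
$$\int_{y_1(t)}^{y_2(t)}(1+R^2)\,dx\lesssim\int_{y_1(t_0)}^{y_2(t_0)}\big(1+R^2(t_0,x)\big)\,dx,$$
with a constant independent of $t_0$. Weak continuity and the energy hypothesis imply $(R,S)(t_0)\to(R_0,S_0)$ in $L^2$. Letting $t_0\to0$ gives (4.1). ∎

## 5. The cascade

Fix $u_*$ with $c'(u_*)\ne0$. An affine change of $u$, with the corresponding change of $c$, preserves (1.1) and (D). So we may assume $u_*=0$ and $k(0)=1$. Set
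$$q=\tfrac{99}{100},\qquad\lambda=\tfrac32,\qquad b=\frac1{3(q^3+1/2)},\qquad s_n=sq^n,\qquad L=\sqrt s .$$
The parameter $s>0$ is small. In this section, implied constants depend only on $c$, and not on $s$, $n$, or the parameters $N,\sigma$ below.

### 5.1. The reference solution

Partition intervals $(0,X_0]$ and $(0,Y_0]$ into the following blocks, listed in increasing order:
$$X:\ \dots,I_2,K_2,I_1,K_1,I_0,K_0,\qquad\quad Y:\ \dots,H_2,J_2,H_1,J_1,H_0 .$$
Their lengths are
$$|I_n|=|H_n|=|J_n|=s_n,\qquad|K_n|=bs_n^3 .$$
The blocks $I_n$ and $J_n$ are the collapsing packets, and $K_n$ and $H_n$ are spacers. The index decreases as time advances: $I_n$ dies inside $J_n$, which then crosses $I_{n-1}$ and dies inside $K_{n-1}$.

Let $X_n$ be the right end of $K_n$. For $n\ge1$, let $Y_n$ be the top of $J_n$, let $Y_n^*$ be the midpoint of $J_n$, and let $X_n^*$ be the midpoint of $K_{n-1}$. Put $Y_0^*=Y_0$. The rectangle $Q_n=[0,X_n]\times[0,Y_n]$ has sides $O(s_n)$.

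Work on $\mathcal B=[-L,X_0]\times[-L,Y_0]$. Call a label *calm* if it is negative or lies in a spacer. Prescribe weights and side conditions as follows.

| label | weight | side condition |
|---|---|---|
| calm $X$ | $\varphi=1$ | $(A,B)(X,0)=(1,0)$ |
| $X\in I_n$ | $\varphi=\mathbf 1_{Y<Y_n^*}$ | $(A,B)(X,Y_n^*)=(0,1)$ |
| calm $Y$ | $\psi=1$ | $(C,D)(0,Y)=(1,0)$ |
| $Y\in J_n$ | $\psi=\mathbf 1_{X<X_n^*}$ | $(C,D)(X_n^*,Y)=(0,1)$ |

Fix $N\ge1$, and reset the weights to zero on all blocks of index $>N$. These *void* labels influence nothing, and we ignore them from now on. Write $I,J,H,K$ for the unions of the remaining blocks of each type. Define
$$v(X,Y)=\int_0^X(\varphi AB)(X',0)\,dX'+\int_0^Y(\psi CD)(X,Y')\,dY' .$$

Integrate the four equations for $A,B,C,D$ from their side conditions. Since $\mathcal B$ has sides $O(L)$, this defines a contraction on the ball of radius $3$ in $L^\infty(\mathcal B)^4$. Its fixed point is the *reference solution*. Increasing $N$ changes the map by $O(s_N)$, so the fixed points converge uniformly as $N\to\infty$.

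On $I_n$ we have $B=1+O(L)$, so $A$ is nonincreasing in $Y$ and vanishes where $\varphi$ jumps. The same holds for $C$ on $J_n$. Thus (D) holds. Consequently $(\varphi AB)_Y=(\psi CD)_X$, which gives $v_X=\varphi AB$.

For $\sigma\in[0,1]$, take the values of the reference solution on the two axes, and increase $A(X,0)$ on $I_N$ by the constant
$$\sigma s^9\lambda^{-N}/s_N\le s_N^8.\tag{5.1}$$
The inequality holds because $\lambda q^9>1$. A *$\sigma$-solution* is any bounded solution of (2.1) and (D) on $Q_0$ with these values of $(A,B)(X,0)$ and $(C,D)(0,Y)$, and with $v(0,0)=0$. The reference solution is a $0$-solution.

**Lemma 5.1.** *Every $\sigma$-solution has the following properties, for those blocks that are present.*

*(a) On $Q_n$, the following equal $1+O(s_n)$: $k$; $A$ for $X\in K$; $B$ for $X\in I$; $C$ for $Y\in H$; $D$ for $Y\in J$. Moreover $\varphi A=A_+$ and $\psi C=C_+$.*

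*(b) Let $X\in I_n$. Then $|A|\lesssim s_n$ for $Y\le Y_n$, $A=s_n+O(s_n^2)$ on $J_{n+1}$, and $A=O(s_n^2)$ on $J_n$. For $n\ge1$, the label dies within distance $O(s_n^2)$ of $J_n$.*

*(c) Let $Y\in J_n$. Then $|C|\lesssim s_n^3$ for $X\le X_{n-1}$, the label dies in $K_{n-1}$, and*
$$C=T_n+O(s_n^4)\ \text{ on }I_n,\qquad T_n=\tfrac43s_{n-1}^3 .$$

*Proof.* The data are bounded by $2$ and $Q_0$ is small, so a continuity argument bounds $A,B,C,D$ by $3$. Integration along lines gives the estimates in (a). Hence $A$ is nonincreasing in $Y$ for $X\in I$, and (D) gives $\varphi A=A_+$. The same holds for $C$.

The side conditions give $C(0,Y)=O(s_m)$ on $J_m$. So for $X\in I_n$ and $Y\le Y_{\max(n-1,0)}$,
$$A(X,Y)=A(X,0)-|H\cap[0,Y]|+O(s_n^2).$$
For the reference solution, this shows that $A(X,0)=|H\cap[0,Y_n^*]|+O(s_n^2)$. By (5.1), the same is true for every $\sigma$. This proves (b).

Let $Y\in J_n$. By (b), $A_+^2$ vanishes on $I_m$ for $m>n$, is $O(s_n^4)$ on $I_n$, and equals $s_{n-1}^2+O(s_n^3)$ on $I_{n-1}$. So for $X\le X_{n-1}$,
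$$C(X,Y)=C(0,Y)-\omega(X)+O(s_n^4),\qquad\omega(X)=|K\cap[0,X]|+s_{n-1}^2|I_{n-1}\cap[0,X]| .$$
The reference solution shows that $C(0,Y)=\omega(X_n^*)+O(s_n^4)$. Finally, for $X\in I_n$,
$$\omega(X_n^*)-\omega(X)=bs_n^3+s_{n-1}^3+\tfrac b2s_{n-1}^3=T_n .$$
This proves (c). ∎

### 5.2. Amplification

Compare a $\sigma_1$-solution with a $\sigma_2$-solution, and write $\delta$ for the second minus the first. Let $\xi_m$ be the right end of $I_m$. Define
$$p_N=(\sigma_2-\sigma_1)s^9\lambda^{-N},\qquad p_{m-1}=2s_{m-1}^3\int_{J_m}\delta D(\xi_m,Y)\,dY\quad(1\le m\le N),$$
$$Z_n=\sum_{m=n}^N\int_{I_m}\sup_{0\le Y\le Y_m}|\delta A|\,dX,\qquad Z_{N+1}=0 .$$

**Proposition 5.2.** *Let $1\le n\le N$. Suppose that for each $m>n$, in both solutions, the labels of $I_m$ die inside $J_m$. Then*
$$s_n\,\delta A=p_n+O(s_nZ_n),\qquad|\delta B|\lesssim Z_n/s_n^2\qquad\text{on }I_n\times J_n,\tag{5.2}$$
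$$Z_n\le Z_{n+1}+|p_n|+O(s_nZ_n).\tag{5.3}$$
*If the hypothesis also holds for $m=n$, then*
$$p_{n-1}=-\lambda p_n+O(s_nZ_n).\tag{5.4}$$

*Proof.* We work in $Q_n$ and write $Z=Z_n$.

**Step 1: $Z$ controls all differences.** Let $\alpha(X)=s_m$ on $I_m$ and $\alpha=1$ on $K$. Let $\gamma(Y)=s_m^3$ on $J_m$ and $\gamma=1$ on $H$.

The *relevant segment* of a line is its part in $Q_n$, further restricted to $Y\le Y_m$ for a vertical line $X\in I_m$, and to $X\le X_{m-1}$ for a horizontal line $Y\in J_m$. In the rest of $Q_n$ the label is dead in both solutions. On relevant segments, $|A|\lesssim\alpha$ and $|C|\lesssim\gamma$.

Let $\hat A(X),\hat B(X),\hat C(Y),\hat D(Y)$ be the suprema of $|\delta A|,|\delta B|,|\delta C|,|\delta D|$ on relevant segments. Let $\hat v=\sup_{Q_n}|\delta v|$. We claim that
$$W:=\hat v+\int(\hat A+\alpha\hat B)\,dX+\int(\hat C+\gamma\hat D)\,dY\lesssim Z.\tag{5.5}$$

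Let $\mathcal A$ be the set of points lying on both a vertical and a horizontal relevant segment. Its sections satisfy
$$|\mathcal A_X|\lesssim\min(\alpha(X),s_n),\qquad\int_{\mathcal A^Y}\alpha^2\,dX\lesssim\min(\gamma(Y),s_n^3).\tag{5.6}$$
Subtract the equations, using $\varphi A=A_+$ and $\psi C=C_+$:
$$\begin{aligned}
\hat A(X)&\lesssim|\delta A(X,0)|+\int_{\mathcal A_X}\big[\gamma^2(\hat v+\hat B)+\gamma\hat C\big]\,dY,\\
\hat B(X)&\lesssim\int_{\mathcal A_X}\big[\alpha(\hat v+\hat D+|\delta\psi|)+\hat A\big]\,dY,\\
\hat C(Y)&\lesssim\int_{\mathcal A^Y}\big[\alpha^2(\hat v+\hat D)+\alpha\hat A\big]\,dX,\\
\hat D(Y)&\lesssim\int_{\mathcal A^Y}\big[\gamma(\hat v+\hat B+|\delta\varphi|)+\hat C\big]\,dX .
\end{aligned}$$
Also $\hat v\lesssim\int(\hat A+\alpha\hat B)\,dX$, because $\delta v(0,Y)=0$.

When a label $X$ dies in one solution, its value of $A$ in the other is at most $\hat A(X)$. From then until it dies there too, $-A_Y\gtrsim\gamma^2$, by Lemma 5.1 and the hypothesis. Forward labels die in $K$, where $-C_X\gtrsim1$. Therefore
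$$\int_{\mathcal A_X}\gamma^2|\delta\varphi|\,dY\lesssim\hat A(X)\mathbf 1_I(X),\qquad\int_{\mathcal A^Y}\alpha^2|\delta\psi|\,dX\lesssim\hat C(Y).\tag{5.7}$$
Integrate the four inequalities above with the indicated weights. Using (5.6), (5.7), and $\gamma^2\le s_n$ on $J$, we obtain
$$\begin{aligned}
\int_J\gamma\hat D&\lesssim Z+s_nW,\\
\int\hat C&\lesssim\int_J\gamma\hat D+s_nW,\\
\int\alpha\hat B&\lesssim\int_J\gamma\hat D+\int\hat C+s_nW,\\
\int_H\hat D&\lesssim\int\alpha\hat B+Z+s_nW,\\
\int_K\hat A&\lesssim s_nW .
\end{aligned}$$
Since $\int_I\hat A=Z$, these give $W\lesssim Z+s_nW$. This proves (5.5). In particular, $|p_n|\lesssim Z$.

On $\mathcal A$ we have
$$\delta D_X=-\delta\varphi\,k_2B_2^2C_2+r,\qquad|r|\lesssim\gamma(\hat v+\hat B)+\hat C .$$
On the part of $\mathcal A$ where $Y\in J_n\cup J_{n+1}$, we have $\gamma\lesssim\alpha$. So (5.5) gives
$$\iint_{\mathcal A\cap\{Y\in J_n\cup J_{n+1}\}}|r|\,dX\,dY\lesssim Z.\tag{5.8}$$

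**Step 2: $J_{n+1}$ changes the lifetime of $I_n$.** Let $n<N$ and $X\in I_n$. On $[\xi_{n+1},X]\times J_{n+1}$, both weights $\varphi$ equal $1$. So (5.8) gives
$$\int_{J_{n+1}}\delta D(X,Y)\,dY=\frac{p_n}{2s_n^3}+O(Z).$$
The forward labels alive on this vertical line are those in $H\cup J_{n+1}\cup J_n$, and they have $\psi=1$ in both solutions. For them,
$$\delta B_Y=-k_2A_2(D_1+D_2)\,\delta D+O(s_n\hat v+\hat A).$$
By Lemma 5.1, the factor $k_2A_2(D_1+D_2)$ is $O(s_n)$ on $H$, is $2s_n+O(s_n^2)$ on $J_{n+1}$, and is $O(s_n^2)$ on $J_n$. By (5.5), $\int_H\hat D\lesssim Z$ and $\int_{J_n\cup J_{n+1}}\hat D\lesssim Z/s_n^3$. Hence
$$\delta B=-\frac{p_n}{s_n^2}\,\mathbf 1_{H_n\cup J_n}(Y)+O\big(Z/s_n+s_n\hat A\big)\qquad(Y\notin J_{n+1}),$$
and $|\delta B|\lesssim Z/s_n^2+s_n\hat A$ for all $Y\le Y_n$.

Insert these estimates into
$$\delta A_Y=-k_2(C_2)_+^2\,\delta B+O(\gamma^2\hat v+\gamma\hat C).$$
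The coefficient $k_2(C_2)_+^2$ is $1+O(s_n)$ on $H$ and $O(s_n^6)$ on $J$. We obtain
$$\delta A(X,Y)=\frac{p_n}{s_n^2}\,|H_n\cap[0,Y]|+O\big(Z+s_n^2\hat A(X)\big).$$
For $n=N$ there is no block $J_{n+1}$, but $\delta A(X,0)=p_N/s_N$. The same calculation gives $\delta A=p_N/s_N+O(Z+s_N^2\hat A)$.

In either case, taking the supremum in $Y$ gives $\hat A\lesssim Z/s_n$. The error in $\delta A$ is therefore $O(Z)$. This proves (5.2) and (5.3).

**Step 3: the death of $I_n$ changes the energy of $J_n$.** Suppose that $X\in I_n$ dies at $Y^{(1)},Y^{(2)}\in J_n$ in the two solutions. On $I_n\times J_n$ we have $A_Y=-T_n^2(1+O(s_n))$. Since $A_2(X,Y^{(1)})=\delta A(X,Y^{(1)})$, estimate (5.2) gives
$$Y^{(2)}-Y^{(1)}=T_n^{-2}\big(p_n/s_n+O(Z)\big).$$
In $[0,\xi_n]\times J_n$, the difference $\delta\varphi$ is supported in $I_n\times J_n$. It has one sign on each vertical line, with integral $Y^{(2)}-Y^{(1)}$. There $k_2B_2^2C_2=T_n(1+O(s_n))$. By (5.8),
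$$\int_{J_n}\delta D(\xi_n,Y)\,dY=-T_n^{-1}\big(p_n+O(s_nZ)\big).$$
Since $2s_{n-1}^3/T_n=\lambda$, this is (5.4). ∎

Let $P^-,P^+$ be the left and right lower corners of $I_1\times J_1$. Put $\Theta=v(P^+)-v(P^-)$.

**Corollary 5.3.** *If $s$ is small, then for every $N$, any $\sigma_1$-solution and any $\sigma_2$-solution satisfy*
$$|\delta\Theta|\ge\tfrac12s^9|\sigma_2-\sigma_1| .$$

*Proof.* First compare the reference solution with a $\sigma$-solution. We show by downward induction on $n$ that $I_n$ dies inside $J_n$, and that
$$Z_n\le5|p_n|,\qquad p_{n-1}=-\lambda\big(1+O(s_n)\big)p_n.\tag{5.9}$$

Assume this for all larger indices. Then $Z_{n+1}\le\frac5{1.4}|p_n|$. Since $1+\frac5{1.4}<5$, estimate (5.3) gives $Z_n\le5|p_n|$. Since $\sum s_m=O(s)$,
$$|p_n|=\lambda^{N-n}|p_N|\,(1+O(s))\le2s^9\lambda^{-n}\le2s_n^9 .$$
By (5.2), $|\delta A|\lesssim s_n^8$ on $I_n\times J_n$. In the reference solution, $A$ has opposite signs at the two ends of $J_n$, with $|A|\gtrsim s_nT_n^2\gtrsim s_n^7$. So $I_n$ dies inside $J_n$ in the $\sigma$-solution too. Now (5.4) completes the induction, with a constant in (5.9) that does not depend on $n$.

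The hypotheses of Proposition 5.2 therefore hold for any pair of solutions, and the same induction gives (5.9) for that pair. In particular,
$$|p_1|=\lambda^{-1}s^9|\sigma_2-\sigma_1|\,(1+O(s)).$$
Finally, $\Theta=\int_{I_1}AB\,dX$ along the bottom of $J_1$. There $B=1+O(s)$ and $A=O(s^2)$. So (5.2) gives $\delta\Theta=p_1(1+O(s))$. ∎

## 6. Proof of Theorem 1

**Step 1: from the axes to Cauchy data.** Repeat the contraction of Section 5.1 with the same weights, now prescribing on the axes the reference values perturbed by (5.1). We use the result only on
$$\mathcal B^-=\mathcal B\cap\{X\le0\text{ or }Y\le0\},$$
where all non-void weights equal $1$. As $N\to\infty$, these solutions converge uniformly to a limit independent of $\sigma$.

Calm labels have $A=1+O(L)$ or $C=1+O(L)$. For $X\in I$ and $Y\le0$ we have $A(X,Y)\ge A(X,0)+|Y|/2$, and likewise for $C$. So for each $N$, both $A$ and $C$ are bounded away from zero on $\mathcal B^-$.

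Fix $x_*\in\mathbb R$. Define $(t,x)$ by (2.3), with $(t,x)(0,0)=\big(L/(2\sqrt{c(0)}),\,x_*\big)$. Since $X_0,Y_0=O(L^2)$,
$$\sqrt{c(0)}\;t=L/2+X+Y+O(L^2).$$
Thus $\{t=0\}$ is a decreasing curve joining the top of $\mathcal B$ to its right side. On it $A,C\gtrsim L$, and
$$dx=2\sqrt c\,\varphi A^2\,dX=-2\sqrt c\,\psi C^2\,dY .$$
Its image is an interval within distance $O(L)$ of $x_*$. On this interval set
$$u_0=V^{-1}(v),\qquad R_0=B/A,\qquad S_0=D/C .$$
These are compatible, since $dv=(R_0-S_0)\,dx/(2\sqrt c)$. They satisfy $|u_0|\lesssim L$, $|R_0|+|S_0|\lesssim1/L$, and $\int(R_0^2+S_0^2)\,dx\lesssim L$.

Take any background datum with bounded, compactly supported $u_0',u_1$ and with $u_0(x_*)=u_*$. Use its $R_0,S_0$ outside the interval, and extend $u_0$ by $F(u_0)'=(R_0-S_0)/2$. Call the resulting datum $f_{N,\sigma}$.

As $N\to\infty$, the curves converge, and so do $x$, $dx/dX$ and $B/A$ along them, boundedly and for a.e. $X$. By a change of variables, $R_0$ converges weakly in $L^2$ and its norm converges. So it converges strongly, and the same holds for $S_0$. Hence
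$$f_{N,\sigma}\to f\quad\text{in }\mathcal H,$$
where $f$ is independent of $\sigma$ and has bounded, compactly supported $u_0',u_1$.

As $s\to0$, $f$ tends to the background datum. Admissible backgrounds are dense in $\mathcal H$, because $u_0$ can be made to reach $u_*$ far away at arbitrarily small cost in $\|u_0'\|_{L^2}$. So the data $f$ form a dense set.

**Step 2: every solution with data $f_{N,\sigma}$ contains a $\sigma$-solution.** Relabel each vertical line by its initial position $\tilde X=x$, and each horizontal line by $\tilde Y=-x$. Divide $(A,B)$ by $(d\tilde X/dX)^{1/2}$ and $(C,D)$ by $(d\tilde Y/dY)^{1/2}$. This deletes the void labels and is otherwise bi-Lipschitz. It preserves (2.1), (2.3) and (D), and it produces the initial values (2.2).

Undoing this relabelling, we may regard any dissipative solution with data $f_{N,\sigma}$ as a bounded solution on the part of $\mathcal B$ above the curve. On $\mathcal B^-$ it agrees with the solution of Step 1. Indeed, suppose they agree there for $X+Y\le\tau$. Since $A,C$ are bounded away from zero and Lipschitz along lines, the weights remain $1$ for a further fixed increment of $\tau$. Gronwall's inequality gives agreement on that increment. Therefore its restriction to $Q_0$ is a $\sigma$-solution.

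**Step 3: the limit.** Choose any $u^{N,\sigma}\in\operatorname{Sol}(f_{N,\sigma})$, which is possible by Theorem 2. Let $N\to\infty$ along one fixed free ultrafilter. By Lemma 3.1 and (2.9), for every $\sigma$ we obtain $u^\sigma\in\operatorname{Sol}(f)$, together with its representation $(\Phi^\sigma,v^\sigma)$.

In the labels of Section 2, the points $P^\pm$ converge to points $P_\infty^\pm$ independent of $\sigma$. By Corollary 5.3, the numbers
$$\Theta^\sigma=V\big(u^\sigma(\Phi^\sigma(P_\infty^+))\big)-V\big(u^\sigma(\Phi^\sigma(P_\infty^-))\big)$$
satisfy $|\Theta^\sigma-\Theta^{\sigma'}|\ge\frac12s^9|\sigma-\sigma'|$.

It remains to show that $\Theta^\sigma$ is determined by the function $u^\sigma$. Each point $\Phi^\sigma(P_\infty^\pm)$ is the intersection of two characteristics of $u^\sigma$ whose starting points do not depend on $\sigma$. By (2.4), they stay within distance $O(L)$ of $(0,x_*)$ until they meet. For small $s$, the uniform Hölder bound gives $a\ge a_0>0$ in a much larger neighbourhood.

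Since $R_0,S_0$ are bounded, Proposition 2.2(c) bounds $R$ and $S$ from below near these characteristics. By Lemma 4.1 and its forward analogue, the characteristics are unique. So $u^\sigma$ determines $\Theta^\sigma$.

The solutions $u^\sigma$, $0\le\sigma\le1$, are therefore pairwise distinct, which proves (a). If a selection were continuous at $f$, we could take $u^{N,\sigma}$ to be the selected solutions. All the $u^\sigma$ would then coincide, a contradiction. This proves (b).

Outside the short interval, the argument used only boundedness of $R_0,S_0$ and a bound on the energy. So $u_0$ may also be cut off to have compact support. ∎
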